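\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ot}{\otimes}
\newcommand{\Tr}{\operatorname{Tr}}
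\newcommand{\End}{\operatorname{End}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Spreadability and braid statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a de Finetti theorem in which the commutation relations between the
random variables are part of the conclusion. A spreadable sequence in a tracial
probability space is called quasi-regular if, after its extension to rational
times, deleting one variable leaves a quasi-regular subalgebra. We show that these
sequences are exactly the conditionally independent, identically distributed
sequences with braid statistics: they live in the braided tensor powers of an
algebra in a unitary braided tensor category generated by dualizable objects. The
category is constructed from the distribution, and the sequence is exchangeable if
and only if the braiding is symmetric. Such a model also exists for every tracial
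representation of the partial shifts monoid with at most exponential dimension
growth. As an application, the local representations of the Thompson monoid $F^+$
on these probability spaces all come from Jones' construction with forests.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The purpose of this paper is to show that spreadability, together with a
finiteness condition from subfactor theory, forces noncommutative random variables
to obey braid statistics. No braid group and no tensor category enters the
hypotheses. Both are reconstructed from the joint distribution.

We begin with the classical situation. A sequence of random variables is
\emph{spreadable} if all of its subsequences have the same distribution.
Ryll-Nardzewski \cite{RN57} proved that such a sequence is exchangeable, and hence
conditionally independent and identically distributed. This conclusion describes
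the sequence completely, because all joint moments can be computed from the
conditional law of one variable.

For noncommutative random variables, K\"ostler \cite{Ko10} proved that
spreadability still implies conditional independence, in the sense of commuting
squares. But independence of this kind does not tell us how to compute a moment
such as $\tau(a_0b_1c_0d_1)$, in which the two times alternate. Gohm and K\"ostler
\cite{GK09} showed that representations of the braid group produce spreadable
sequences which are not exchangeable. Evans, Gohm and K\"ostler \cite{EGK17}
identified spreadability with a semi-cosimplicial structure, that is, with a
representation of the partial shifts monoid
\[
S^+=\langle h_0,h_1,\ldots\mid h_kh_\ell=h_{\ell+1}h_k\text{ for }k\le\ell\rangle^+ .
\]
K\"ostler, Krishnan and Wills \cite{KKW} then found that the Thompson monoid $F^+$,
whose generators $g_k$ satisfy these relations only for $k<\ell$, plays the same
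role for Markovianity. They asked how their representations are related to those
which Jones \cite{Jo17,Jo18} built from planar algebras and tensor categories.

Complete descriptions of invariant distributions are known when the commutation
relations are prescribed. The model result is St{\o}rmer's theorem for tensor
products \cite{St69}. It has counterparts for fermions \cite{CF12}, parafermions
\cite{BJLW20}, noncommutative tori \cite{CDGR25}, and tensor products twisted by a
bicharacter \cite{ADR25,DR26,FV26}. These are the results closest to ours. They fix
the algebra and determine its invariant states, which need not be tracial. We work
with traces and ask the complementary question:
\begin{center}
\emph{Which commutation relations can a spreadable sequence have?}
\end{center}

Freely independent variables satisfy no commutation relations, so some hypothesis
is needed. A spreadable sequence $\iota\equiv(\iota_n)_{n\ge0}$ of trace-preserving
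embeddings $\cA\to\cM$ extends canonically to a family $(\iota_t)_{t\in\Qset}$ whose
distribution is invariant under increasing maps.

\begin{Definition}\label{def:qr}
A spreadable sequence $\iota$ in a tracial probability space is
\emph{quasi-regular} if the inclusion
\[
\bigvee_{t\in\Qset\setminus\{0\}}\iota_t(\cA)\ \subset\ \bigvee_{t\in\Qset}\iota_t(\cA)
\]
is quasi-regular. This means that the $L^2$-space of the larger algebra is spanned
by bimodules over the smaller algebra which have finite right dimension.
\end{Definition}

This holds if the inclusion has finite Jones index. It also holds for all classical
sequences, and whenever one variable can be moved past another by finite linear
relations, as in the algebras listed above (Example \ref{ex:relations}).

The models for such sequences are as follows. Let $\cN\subset\cB$ be an inclusion of
tracial von Neumann algebras and put $X=L^2(\cB)$. We call the inclusion
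\emph{braided} if $X$, with its unit and multiplication, belongs to a tensor
category of $\cN$-bimodules with a unitary braiding $c$, and is spanned by
dualizable subobjects (Definition \ref{def:braided}). The relative tensor powers of
$X$ then carry tracial von Neumann algebras, the \emph{braided powers} of $\cB$.
They are generated by copies $\lambda_0(\cB),\lambda_1(\cB),\ldots$ of $\cB$ which
are independent over $\cN$. For $k<\ell$ these copies satisfy, in the $L^2$-sense,
\[
\lambda_\ell(b)\,\lambda_k(a)=\sum_i\lambda_k(a_i)\,\lambda_\ell(b_i),
\qquad\text{where}\quad c_{X,X}(b\ot a)=\sum_i a_i\ot b_i .
\]
This is a von Neumann algebraic version of Majid's braided tensor product
\cite{Ma95}. All joint moments are determined by $\cN\subset\cB$ and $c$. We say that
a sequence $\iota$ is \emph{anyonic} if it has the same distribution as
$(\lambda_n\circ\kappa)_{n\ge0}$, for some braided inclusion $\cN\subset\cB$ and some
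trace-preserving embedding $\kappa\colon\cA\to\cB$.

\begin{Theorem}\label{thm:main}
For a sequence $\iota$ of random variables in a tracial probability space, the
following are equivalent:
\begin{enumerate}
\item[(a)] $\iota$ is spreadable and quasi-regular;
\item[(b)] $\iota$ is anyonic.
\end{enumerate}
If these conditions hold, the distribution of $\iota$ determines a canonical braided
inclusion which realizes $\iota$. Its braiding satisfies $c_{X,X}^2=1$ if and only
if $\iota$ is exchangeable.
\end{Theorem}

Within this class, the monodromy $c_{X,X}^2$ is therefore the only obstruction to
Ryll-Nardzewski's theorem. For commutative algebras the braiding is the flip, and we
recover the classical result.

Our second result has a hypothesis which involves only counting dimensions. It
applies to representations of $S^+$ which need not be generated by a single sequence.
The notion of a tower is recalled in Subsection \ref{ss:rational}. For a sequence one
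may take the algebras generated by its initial segments.

\begin{Theorem}\label{thm:growth}
Let $\varrho$ be a representation of $S^+$ on a tracial probability space
$(\cM,\tau)$, with a tower $(\cM_n)$ such that $\dim\cM_n\le C^{n+1}$ for some
constant $C$ and all $n\ge0$. Then $(\cM,\tau,\varrho)$ embeds equivariantly into
the infinite braided power of a braided inclusion. In particular, a tracial
spreadable sequence is anyonic if, for all $n$, its first $n$ variables generate an
algebra of dimension at most $C^n$.
\end{Theorem}

We next turn to the Thompson monoid. Given $\varrho$, put $\beta_k=\varrho(h_k)$. A
representation $\rho$ of $F^+$ on the same probability space is called
\emph{local} if the endomorphisms $\alpha_k=\rho(g_k)$ satisfy
\begin{equation}\label{eq:local}
\beta_k\alpha_\ell=\alpha_{\ell+1}\beta_k\ \ (k\le\ell),\qquad
\alpha_k\beta_\ell=\beta_{\ell+1}\alpha_k\ \ (k<\ell),\qquad
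\alpha_k\beta_k=\beta_k\beta_k .
\end{equation}
These relations say that $\alpha_k$ splits the $k$-th time into two and only
relabels the other times. The tensor product construction in
\cite[Subsection 5.1]{KKW} is of this kind when the same splitting map is used in
every position. A \emph{comultiplication} of a braided inclusion is a
trace-preserving embedding of $\cB$ into its braided square which fixes $\cN$ and
whose $L^2$-extension $R\colon X\to X\ot X$ is a morphism of the category.

\begin{Theorem}\label{thm:thompson}
Every comultiplication of a braided inclusion defines a local representation of
$F^+$ on the infinite braided power, in which $g_k$ is implemented by
\[
1_X^{\ot k}\ot R\ot1_X\ot1_X\ot\cdots .
\]
Conversely, let $\varrho$ be as in Theorem \ref{thm:growth}, or let it be the
representation on the algebra generated by a quasi-regular spreadable sequence. Then
every local representation of $F^+$ on $(\cM,\tau)$ is the restriction of one of this
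form.
\end{Theorem}

The assignment $n\mapsto X^{\ot n}$, with a caret sent to $R$, is a functor on binary
forests of the kind used by Jones; see \cite{BS20} for its operator algebraic form on
ordinary tensor products. Thus Theorem \ref{thm:thompson} answers the question from
\cite{KKW} for this class of representations. We do not classify representations of
$F^+$ which are not local, and we do not treat non-tracial states.

The main idea of the proofs is to condition on more than the tail algebra. We take
for $\cN$ the algebra of all rational times outside $[0,1]$. An increasing map
identifies $\cN$ with the algebra of all times outside any smaller closed interval.
As a consequence, every bimodule map which commutes with the symmetries of $\cN$
extends to the larger algebra. Applied to projections, and combined with a
comparison of dimensions, this shows that the variables at times in $[0,1]$ can be
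multiplied in any order without changing their span. Changing the order gives the
braiding. The same extension property shows that it is natural. This last step is
modelled on the derivation of statistics from locality in algebraic quantum field
theory \cite{DHR71,FRS89}, although here the algebras at different times need not
commute.

The paper is organized as follows. Section \ref{sec:prelim} introduces the extension
to rational times, collects facts on bimodules, and defines braided inclusions.
Section \ref{sec:from} constructs the braiding. Subsection \ref{ss:finite} verifies
the required finiteness condition, first from quasi-regularity and then, by an
entropy argument, from exponential growth. Subsection \ref{ss:exch} treats
exchangeability and trivial tail algebras. Section \ref{sec:constr} constructs
representations of $S^+$ and $F^+$ from an arbitrary braided inclusion and completes
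the proofs of Theorems \ref{thm:main} and \ref{thm:thompson}.

\section{Preliminaries}\label{sec:prelim}

A \emph{tracial probability space} $(\cM,\tau)$ is a von Neumann algebra with a
faithful normal tracial state. Embeddings, random variables and endomorphisms are
unital trace-preserving $*$-homomorphisms. We regard $\cM$ as a subspace of
$L^2(\cM)$, and use the same symbol for an embedding and for the isometry which it
induces on $L^2$. Spans are closed in $L^2$ unless stated otherwise.

\subsection{Partial shifts and rational times}\label{ss:rational}

Let $\varrho\colon S^+\to\End(\cM,\tau)$ be a representation, and put
$\beta_k=\varrho(h_k)$. A \emph{tower} for $\varrho$ is an increasing sequence
$(\cM_n)_{n\ge-1}$ of von Neumann subalgebras which generates $\cM$ and satisfies
\[
\cM_n\subset\cM^{\beta_{n+1}},\qquad \beta_k(\cM_n)\subset\cM_{n+1}\quad(k\ge0).
\]
We always assume that a tower exists. The fixed point algebras $\cM^{\beta_{n+1}}$
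then form the largest tower. If a spreadable sequence $\iota$ generates $\cM$, there
is a representation with $\beta_k\iota_n=\iota_n$ for $n<k$ and
$\beta_k\iota_n=\iota_{n+1}$ for $n\ge k$. The algebras
$\bigvee_{i\le n}\iota_i(\cA)$ form a tower for it, and $\cM^{\beta_0}$ is the tail
algebra \cite{Ko10,EGK17}.

The maps $\beta_k\colon\cM_{n-1}\to\cM_n$, $0\le k\le n$, satisfy the cosimplicial
identities. They therefore define a functor $S\mapsto\cM_{|S|-1}$ on finite totally
ordered sets and strictly increasing maps \cite{EGK17}. Its inductive limit over the
finite subsets of $\Qset$ is a tracial probability space $(\cR,\tau)$, the
\emph{rational extension}. We write $\cR^\circ_S$ for the copy of $\cM_{|S|-1}$ at $S$.

The group $G$ of increasing bijections of $\Qset$ acts on $\cR$. For finite $S$, let
$\cR_S\supset\cR_S^\circ$ be the fixed point algebra of the pointwise stabilizer
$G_S$. For arbitrary $I\subset\Qset$ put
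\[
\cR_I=\bigvee_{S\subset I\text{ finite}}\cR_S,\qquad H_I=L^2(\cR_I).
\]
Let $E_I$ denote both the conditional expectation onto $\cR_I$ and the projection
onto $H_I$.

Every finite set $S$ is an initial segment of an increasing sequence in $\Qset$, and
over that sequence any two towers generate the same copy of $\cM$. Hence $\cR$, the
action of $G$ and the algebras $\cR_I$ do not depend on the tower. For a spreadable
sequence we obtain random variables $\iota_t\colon\cA\to\cR$, $t\in\Qset$, which
generate $\cR$.

Part (i) of the next lemma also follows from Tsankov's description of the unitary
representations of $G$ \cite{Ts12}. We give the usual averaging proof.

\begin{Lemma}\label{lem:rational}
Let $I,I'\subset\Qset$.
\begin{enumerate}
\item[(i)] $E_IE_{I'}=E_{I\cap I'}$.
\item[(ii)] A strictly increasing map $g\colon I\to\Qset$ induces, functorially, an
isomorphism $\pi_g\colon\cR_I\to\cR_{g(I)}$. Its restriction to $\cR_S$ depends only
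on $g|_S$.
\item[(iii)] If $I$ is order isomorphic to $\Qset$, then
$\cR_I=\bigvee_{S\subset I}\cR_S^\circ$.
\item[(iv)] $\cR_\emptyset\cong\cM^{\beta_0}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) By approximation it suffices to treat finite sets $S,T$. Let $s\in S\setminus T$,
$S_0=S\setminus\{s\}$ and $y\in H_S$. For $r$ in the same interval of
$\Qset\setminus S_0$ as $s$, put $y_r=gy$, where $g\in G_{S_0}$ and $g(s)=r$. The
number $\operatorname{Re}\langle y_r,y_{r'}\rangle$ is the same for all $r\ne r'$.
Hence the averages of $y_r$ over $n$ distinct points converge as $n\to\infty$, and
the limit does not depend on the points. It is fixed by $G_{S_0}$ and lies in the
closed convex hull of $G_{S_0}y$, so it equals $E_{S_0}y$.

If $r$ is close to $s$, we can choose $g$ to fix $T$ as well, and then
$E_Ty_r=E_Ty$. Thus $E_TE_S=E_TE_{S_0}$. Removing the points of $S\setminus T$ one at
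a time gives the claim.

(ii) On $\cR_S$, let $\pi_g$ be the action of any element of $G$ which extends
$g|_S$. These maps are well defined and compatible.

(iii) Let $S\subset I$ be finite, and approximate $x\in\cR_S$ by an element of some
$\cR_T^\circ$. There is $g\in G_S$ with $g(T)\subset I$, and this $g$ fixes $x$.

(iv) The same argument puts a $G$-fixed element into the copy of $\cM$ over
$\{0,1,2,\ldots\}$, where the translation by $1$ acts as $\beta_0$. Conversely, for
the largest tower we have $\cM^{\beta_0}=\cR^\circ_\emptyset\subset\cR_\emptyset$.
\end{proof}

\subsection{Bimodules and quasi-regular inclusions}\label{ss:bimod}

We use standard facts on bimodules and the basic construction, for which see
\cite{AP}. Quasi-regular and discrete inclusions are studied in \cite{ILP98,Po06}.

Let $\cN\subset\cB$ be an inclusion of tracial probability spaces. Put $X=L^2(\cB)$,
with trace vector $\Omega$ and conjugation $J$. Let $u\colon L^2(\cN)\to X$ be the
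inclusion and $e=uu^*$. The basic construction $\langle\cB,e\rangle=(J\cN J)'$ has a
faithful normal semifinite trace with $\Tr(aeb)=\tau(ab)$. The projections of
\[
\cZ=\cN'\cap\langle\cB,e\rangle
\]
correspond to the $\cN$-subbimodules of $X$.

A closed right submodule $K=pX$ has a \emph{basis}, that is, a generating family
$(\xi_i)$ such that $E_\cN(\xi_i^*\xi_j)$ vanishes for $i\ne j$ and is a projection
for $i=j$. Its right dimension is $\Tr(p)=\sum_i\|\xi_i\|^2$. The inclusion is
\emph{quasi-regular} if $X$ is spanned by subbimodules of finite right dimension.
Equivalently, $\Tr$ is semifinite on $\cZ$.

Let $T\in\langle\cB,e\rangle$ be positive with finite trace. The weakly closed convex
hull of its conjugates by unitaries of $\cN$ has a unique element $\overline T$ of
minimal $\|\cdot\|_{2,\Tr}$-norm. It lies in $\cZ$, has finite trace, and satisfies
\begin{equation}\label{eq:average}
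\Tr(\overline Tp)=\Tr(Tp)\qquad\text{for all projections $p\in\cZ$ of finite trace.}
\end{equation}

\begin{Lemma}\label{lem:descent}
Let $\cN_0\subset\cB_0\subset\cB$ satisfy $\cN_0\subset\cN$ and
$E_\cN|_{\cB_0}=E_{\cN_0}$. If $\cN\subset\cB$ is quasi-regular, then so is
$\cN_0\subset\cB_0$.
\end{Lemma}

\begin{proof}
Otherwise there is a nonzero $\cN_0$-bimodule $Y\subset L^2(\cB_0)$ with no nonzero
subbimodule of finite right dimension. Let $\xi\neq0$ belong to a basis of $Y$. Let
$\theta_0$ and $\theta$ be the projections onto the spans of $\xi\cN_0$ and $\xi\cN$,
in the respective basic constructions. The average $\overline{\theta_0}$ has finite
trace and is supported in $Y$, so it vanishes. For unitaries $v,w\in\cN_0$ we have
\[
\Tr(v\theta v^*w\theta w^*)=\|E_{\cN_0}(\xi^*v^*w\xi)\|_2^2
=\Tr(v\theta_0v^*w\theta_0w^*).
\]
Hence $\overline\theta=0$ as well. By \eqref{eq:average},
$\|p\xi\|^2=\Tr(\theta p)=0$ for every projection $p\in\cZ$ of finite trace. This
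contradicts the quasi-regularity of $\cN\subset\cB$.
\end{proof}

For $T$ as above, define $d_T\in L^1(\cB)_+$ by $\tau(d_Tb)=\Tr(Tb)$ for $b\in\cB$. If
$T\in\cZ$, then $d_T$ commutes with $\cN$. We call a subbimodule $K=pX$
\emph{finite} if $p$ and $JpJ$ have finite trace and both $d_p$ and $d_{JpJ}$ are
bounded. In that case $JK$ is finite too.

From now on $\ot$ denotes the relative tensor product over $\cN$. If $K$ is finite
with basis $(\xi_i)$, then $d_p=\sum_i\xi_i\xi_i^*$. Thus the $\xi_i$ belong to $\cB$,
and $\sum_i\xi_i\ot\eta_i\mapsto\sum_i\xi_i\eta_i$ has norm at most $\|d_p\|^{1/2}$.
Applying this also to $JK$, we see that $K\cap\cB$ is dense in $K$ and that
multiplication defines bounded bimodule maps
\[
m_K\colon K\ot X\to X,\qquad m'_K\colon X\ot K\to X .
\]

\begin{Lemma}\label{lem:finite}
Let a group $\Gamma$ act on $(\cB,\tau)$ and preserve $\cN$. If $X$ is spanned by
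$\Gamma$-invariant subbimodules of finite right dimension, then it is spanned by
$\Gamma$-invariant finite subbimodules.
\end{Lemma}

\begin{proof}
The traces $\Tr$ and $\Tr(J\,\cdot^*J)$ are both semifinite on $\cZ^\Gamma$. So the
projections $p\in\cZ^\Gamma$ on which both are finite have supremum $1$. Fix such a
$p$ and $r>0$. Put
\[
q=1_{[0,r]}(d_p),\qquad q'=1_{[0,r]}(d_{JpJ}),\qquad z=qJq'J,\qquad T=zpz .
\]
Here $q,q'\in(\cN'\cap\cB)^\Gamma$, so $z$ is a projection in $\cZ^\Gamma$. Since
$Jq'J$ commutes with $\cB$, we have $d_T\le qd_pq\le r$. Symmetrically,
$d_{JTJ}\le r$. Hence the projections $1_{[\varepsilon,1]}(T)\le T/\varepsilon$ define
invariant finite subbimodules. Finally, $T\to p$ strongly as $r\to\infty$.
\end{proof}

\begin{Example}\label{ex:relations}
Let $\iota$ be spreadable. Suppose that $L^2(\cA)$ is spanned by finite-dimensional
subspaces $V\subset\cA$ such that, for $m\neq n$, the set $\iota_m(\cA)\iota_n(V)$
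lies in the span of $\iota_n(V)\iota_m(\cA)$. Put $\cQ=\bigvee_{t\ne0}\iota_t(\cA)$.
The span of $\iota_0(V)\cQ$ is then a $\cQ$-bimodule of right dimension at most
$\dim V$. Together these bimodules span a space which contains the trace vector and
is invariant under $\cQ$ and $\iota_0(\cA)$. So $\iota$ is quasi-regular. This covers
commuting variables and variables which commute up to a bicharacter.
\end{Example}

\subsection{Braided inclusions and their powers}\label{ss:braided}

By a \emph{tensor category of $\cN$-bimodules} we mean a linear subcategory $\cC$ of
the category of Hilbert $\cN$-bimodules which contains $L^2(\cN)$ and is closed under
$\ot$, adjoints and subobjects. It need not be full. A \emph{unitary braiding} is a
family of unitary morphisms $c_{Y,Z}\colon Y\ot Z\to Z\ot Y$, natural in both
variables, with
\begin{equation}\label{eq:hexagon}
\begin{aligned}
c_{Y\ot Y',Z}&=(c_{Y,Z}\ot1)(1\ot c_{Y',Z}),\\
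c_{Y,Z\ot Z'}&=(1\ot c_{Y,Z'})(c_{Y,Z}\ot1).
\end{aligned}
\end{equation}

\begin{Definition}\label{def:braided}
A \emph{braided inclusion} is an inclusion $\cN\subset\cB$ of tracial probability
spaces, together with a tensor category $\cC$ of $\cN$-bimodules and a unitary
braiding $c$ on $\cC$, such that:
\begin{enumerate}
\item[(i)] $X=L^2(\cB)$ is an object and $u$ is a morphism of $\cC$;
\item[(ii)] $X$ is spanned by a family $\cK$ of finite subbimodules, closed under
$J$, such that each $K\in\cK$ is a subobject of $X$ and $m_K,m'_K$ are morphisms of
$\cC$.
\end{enumerate}
\end{Definition}

Each $K\in\cK$ is dualizable, with conjugate $JK$. Indeed, for a basis $(\xi_i)$ of
$K$, the morphism $m_K^*u$ sends the trace vector to
$\sum_i\xi_i\ot\xi_i^*\in K\ot JK$. The conjugate equations for $m_K^*u$ and
$m_{JK}^*u$ are the basis expansions in $K$ and $JK$. Note also that
$\bigcup_{K\in\cK}(K\cap\cB)$ is self-adjoint and total in $X$, so it generates $\cB$
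as a von Neumann algebra.

For example, a finite index subfactor $\cN\subset\cB$ is a braided inclusion, with
$\cK=\{X\}$, whenever the full category of $\cN$-bimodules generated by $X$ has a
unitary braiding.

Write $X^n=X^{\ot n}$ and $\Omega_n=\Omega^{\ot n}$, and number the factors of $X^n$
from $0$ to $n-1$. Let $\lambda_0(b)$ be left multiplication by $b\in\cB$ on factor
$0$. For $0\le k<n$ put
\begin{equation}\label{eq:lambda}
w_k=c_{X,X^k}\ot1_{X^{n-k-1}},\qquad \lambda_k(b)=w_k\lambda_0(b)w_k^* .
\end{equation}
Each $\lambda_k$ is a normal representation of $\cB$, and they all agree on $\cN$.
The \emph{$n$-th braided power} $\cB^{(n)}$ is the von Neumann algebra which they
generate, with the vector state of $\Omega_n$.

\begin{Lemma}\label{lem:lambda}
\begin{enumerate}
\item[(i)] For $K\in\cK$ and $b\in K\cap\cB$ we have
$\lambda_k(b)\xi=\ell_k(b\ot\xi)$, where $\ell_k\colon K\ot X^n\to X^n$ is the morphism
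\[
\ell_k=(1_{X^k}\ot m_K\ot1)(c_{K,X^k}\ot1).
\]
\item[(ii)] Let $f\colon X^p\to X^q$ be a morphism. Then $1_{X^i}\ot f\ot1$ intertwines
$\lambda_k$ with $\lambda_k$ if $k<i$, and $\lambda_k$ with $\lambda_{k+q-p}$ if
$k\ge i+p$.
\item[(iii)] For $a,b,b_0,\ldots,b_{n-1}\in\cB$,
\[
\lambda_0(b_0)\cdots\lambda_{n-1}(b_{n-1})\Omega_n=b_0\ot\cdots\ot b_{n-1},\qquad
\lambda_1(b)\lambda_0(a)\Omega_2=c_{X,X}(b\ot a).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) With $Y=X^k$, naturality and \eqref{eq:hexagon} give
\[
c_{X,Y}(m_K\ot1_Y)=(1_Y\ot m_K)(c_{K,Y}\ot1_X)(1_K\ot c_{X,Y}).
\]
This says that $w_k\lambda_0(b)\eta=\ell_k(b\ot w_k\eta)$.

(ii) If $k<i$, the two operators act on different factors. In the other case the map
has the form $\hat f\ot1$ with $\hat f\colon X^k\to X^{k+q-p}$. By naturality,
$(\hat f\ot1)w_k=w_{k+q-p}(1_X\ot\hat f\ot1)$, and the last factor intertwines
$\lambda_0$ with $\lambda_0$.

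(iii) Naturality with respect to $u$ gives
$w_k(\eta\ot\Omega_k\ot\zeta)=\Omega_k\ot\eta\ot\zeta$ and
$c_{X,X}(\Omega\ot a)=a\ot\Omega$. Both formulas follow.
\end{proof}

We show in Proposition \ref{prop:power} that $\Omega_n$ is a trace vector for
$\cB^{(n)}$. By part (ii) with $f=u$, the algebras $\cB^{(n)}$ then have a tracial
inductive limit $\cB^{(\infty)}$, the \emph{infinite braided power}. In it the
sequence $(\lambda_n)_{n\ge0}$ is spreadable, and the generator $h_k$ of $S^+$ acts by
inserting $\Omega$ in position $k$.

\section{\texorpdfstring{Braid statistics from representations of the partial shifts monoid $S^+$}{Braid statistics from representations of the partial shifts monoid}}
\label{sec:from}

Throughout this section $\varrho$ is a representation of $S^+$ with a tower, and
$\cR$ is its rational extension. Intervals are understood to be intervals of $\Qset$.
Put
\[
O=\Qset\setminus[0,1],\qquad \cN=\cR_O,\qquad \cB_T=\cR_{O\cup T}
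\quad(T\subset[0,1]\text{ finite}).
\]
Put $\cB=\cB_{\{0\}}$ and $X=L^2(\cB)$. For $t\in[0,1]$, let
$j_t\colon\cB\to\cB_{\{t\}}$ be the isomorphism induced by the map which fixes $O$ and
sends $0$ to $t$.

Let $\Gamma\subset G$ be the pointwise stabilizer of $[0,1]$. It acts on $\cN$ and on
each $\cB_T$, it commutes with the maps $j_t$, and it acts diagonally on $X^n$. In
this section a \emph{morphism} is a bounded $\cN$-bimodule map which commutes with
$\Gamma$. We will use the following condition.
\begin{equation}
\text{$X$ is spanned by $\Gamma$-invariant subbimodules of finite right dimension.}
\tag{D}\label{eq:D}
\end{equation}

\subsection{Extension of morphisms and nondegenerate commuting squares}

\begin{Lemma}\label{lem:extension}
Let $0\le a\le b\le1$ be rational, let $T,T'\subset[a,b]$ be finite, and put
$\hat O=\Qset\setminus[a,b]$. Let $f\colon H_{O\cup T}\to H_{O\cup T'}$ be a morphism.
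Choose an increasing bijection $g\colon O\cup[a,b]\to\Qset$ which is the identity on
$[a,b]$. Then
\[
\hat f=\pi_gf\pi_g^{-1}\colon H_{\hat O\cup T}\to H_{\hat O\cup T'}
\]
is an $\cR_{\hat O}$-bimodule map which does not depend on $g$ and which extends $f$.
\end{Lemma}

\begin{proof}
The map $\hat f$ is bimodular over $\pi_g(\cN)=\cR_{\hat O}$. Two choices of $g$
differ by an element of $\Gamma$, so they give the same map.

Let $F\subset O$ be finite, with pointwise stabilizer $\Gamma_F\subset\Gamma$. We claim
that the $\Gamma_F$-fixed vectors of $H_{O\cup T}$ are exactly those of $H_{F\cup T}$.
Let $\xi$ be fixed and $\varepsilon>0$. Choose a finite set $F'$ with
$F\subset F'\subset O$ and $\|\xi-E_{F'\cup T}\xi\|<\varepsilon$. Choose
$\gamma\in\Gamma_F$ with $\gamma(F')\cap F'=F$. Then also
$\|\xi-E_{\gamma(F')\cup T}\xi\|<\varepsilon$, and Lemma \ref{lem:rational}(i) gives
$\|\xi-E_{F\cup T}\xi\|<2\varepsilon$. The reverse inclusion is clear.

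It follows that $f(H_{F\cup T})\subset H_{F\cup T'}$. We may choose $g$ to fix $F$
pointwise. Then $\pi_g$ is the identity on both of these spaces, so $\hat f=f$ on
$H_{F\cup T}$. As $F$ varies, these spaces span $H_{O\cup T}$.
\end{proof}

\begin{Proposition}\label{prop:nondeg}
Assume \eqref{eq:D}. Let $\bt=(t_0,\ldots,t_{n-1})$ be distinct points of $[0,1]$,
listed in any order, and let $T$ be the set of these points. Then
\[
U_\bt(b_0\ot\cdots\ot b_{n-1})=j_{t_0}(b_0)\cdots j_{t_{n-1}}(b_{n-1})
\]
defines a unitary morphism $U_\bt\colon X^n\to H_{O\cup T}$.
\end{Proposition}

\begin{proof}
Fix $t\in[0,1]$ and put $\hat\cN=\cR_{\Qset\setminus\{t\}}$. Let
$K\subset H_{O\cup\{t\}}$ be an invariant subbimodule of finite right dimension
$\delta$. Its projection $p$ is a morphism. By Lemma \ref{lem:extension} with
$a=b=t$, the operator $\hat p=\pi_gp\pi_g^{-1}$ is the projection onto an
$\hat\cN$-bimodule $\hat K\subset L^2(\cR)$ which contains $K$. Its right dimension
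over $\hat\cN$ is $\delta$.

By Lemma \ref{lem:rational}(i), $E_{\hat\cN}$ and $E_\cN$ agree on $\cB_{\{t\}}$. Hence
a basis of $K$ over $\cN$ is also a basis of the span of $K\hat\cN$ over $\hat\cN$.
This span is contained in $\hat K$ and has the same finite dimension $\delta$, so it
equals $\hat K$. By \eqref{eq:D} the projections $p$ have supremum $1$, and therefore
so do the projections $\hat p$. We conclude that
\[
\cB_{\{t\}}\hat\cN\quad\text{spans}\quad L^2(\cR).
\]

Now let $S\subset[0,1]\setminus\{t\}$ be finite. For $b\in\cB_{\{t\}}$ and
$y\in\hat\cN$ we have $E_{O\cup S\cup\{t\}}(by)=bE_{O\cup S}(y)$. Thus
$\cB_{\{t\}}\cB_S$ spans $H_{O\cup S\cup\{t\}}$. Moreover $E_{O\cup S}=E_\cN$ on
$\cB_{\{t\}}$. Hence $b\ot\xi\mapsto j_t(b)\xi$ is a unitary morphism from
$X\ot H_{O\cup S}$ onto $H_{O\cup S\cup\{t\}}$. The proposition follows by induction
on $n$.
\end{proof}

\subsection{The canonical braided inclusion}

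Let $\cC$ be the category whose objects are the $\Gamma$-invariant subbimodules of the
powers $X^n$, $n\ge0$, with the morphisms specified above.

\begin{Theorem}\label{thm:canonical}
Assume \eqref{eq:D}. Then $\cC$ has a canonical unitary braiding which makes
$\cN\subset\cB$ a braided inclusion. For every increasing tuple $\bt$ we have
\begin{equation}\label{eq:model}
U_\bt^*\,j_{t_k}(b)\,U_\bt=\lambda_k(b)\qquad(b\in\cB).
\end{equation}
Consequently $(\cM,\tau,\varrho)$ embeds equivariantly into $\cB^{(\infty)}$, and the
image of $\cM_0$ lies in $\lambda_0(\cB)$.
\end{Theorem}

\begin{proof}
Let $\bs$ and $\bt$ be increasing tuples in $[0,1]$, of lengths $n$ and $m$. Write
$\bs<\bt$ if every entry of $\bs$ is smaller than every entry of $\bt$, and write
$\bs\bt$ for the concatenation. If $\bs<\bt$, define
\[
c_{m,n}=U_{\bs\bt}^*U_{\bt\bs}\colon X^m\ot X^n\to X^n\ot X^m .
\]
This is a unitary morphism. It does not depend on the tuples, since any two choices
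are related by an increasing map which fixes $O$.

Since the maps $U$ are given by multiplication, the relation
$U_{\bt\bs}=U_{\bs\bt}c_{m,n}$ remains valid when further points are added on the left
and on the right. Let $\bs<\bt<\bt'$, with lengths $n,m,m'$. Then
\[
U_{\bt\bt'\bs}=U_{\bt\bs\bt'}(1\ot c_{m',n})
=U_{\bs\bt\bt'}(c_{m,n}\ot1)(1\ot c_{m',n}).
\]
Let $\bs<\bs'<\bt$, with lengths $n,n',m$. Then
\[
U_{\bt\bs\bs'}=U_{\bs\bt\bs'}(c_{m,n}\ot1)
=U_{\bs\bs'\bt}(1\ot c_{m,n'})(c_{m,n}\ot1).
\]
These are the identities \eqref{eq:hexagon}.

To prove naturality, let $f\colon X^m\to X^{m'}$ be a morphism. Choose increasing
tuples $\bt,\bt'$ of lengths $m,m'$ in $[\frac13,\frac23]$. Let $\hat f$ be the
extension of $U_{\bt'}fU_\bt^*$ which Lemma \ref{lem:extension} provides for this
interval. Let $\bs$ be an increasing tuple of length $n$ in $[0,\frac13)$ or in
$(\frac23,1]$. The map $\hat f$ is bimodular over the algebras $j_s(\cB)$ for the
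entries $s$ of $\bs$. Therefore
\[
\hat fU_{\bt\bs}=U_{\bt'\bs}(f\ot1),\qquad \hat fU_{\bs\bt}=U_{\bs\bt'}(1\ot f).
\]
For $\bs$ in $[0,\frac13)$ this gives $c_{m',n}(f\ot1)=(1\ot f)c_{m,n}$. For $\bs$ in
$(\frac23,1]$ it gives $c_{n,m'}(1\ot f)=(f\ot1)c_{n,m}$. In particular the maps
$c_{m,n}$ restrict to subobjects, and they define a unitary braiding on $\cC$.

Let $\cK$ be the family of all invariant finite subbimodules of $X$. It is closed
under $J$, and it spans $X$ by Lemma \ref{lem:finite}. The maps $u$, $m_K$ and $m'_K$
commute with $\Gamma$. So we have a braided inclusion.

Let $\bt$ be increasing, and let $\bt'$ be obtained from it by moving $t_k$ to the
front. Then $j_{t_k}(b)U_{\bt'}=U_{\bt'}\lambda_0(b)$ and $U_{\bt'}=U_\bt w_k$. This
proves \eqref{eq:model}. Since $U_\bt$ is onto, the algebras $j_{t_k}(\cB)$ generate
$\cB_T$. We have thus identified $\cB_T$ with $\cB^{(n)}$, and $\tau$ with the vector
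state of $\Omega_n$.

Finally, choose $t_0<t_1<\cdots$ in $[0,1]$. The embeddings
\begin{equation}\label{eq:embedding}
\cM_n\cong\cR^\circ_{\{t_0,\ldots,t_n\}}\subset\cB_{\{t_0,\ldots,t_n\}}\cong\cB^{(n+1)}
\end{equation}
are compatible. On both sides, $h_k$ is induced by the increasing map which fixes $O$
and $t_0,\ldots,t_{k-1}$ and sends $t_i$ to $t_{i+1}$ for $i\ge k$. So the resulting
embedding of $\cM$ is equivariant.
\end{proof}

\subsection{Quasi-regularity and exponential growth}\label{ss:finite}

\begin{Proposition}\label{prop:qr}
If $\cM$ is generated by a quasi-regular spreadable sequence, then \eqref{eq:D} holds.
\end{Proposition}

\begin{proof}
There is an increasing bijection $O\cup\{0\}\to\Qset$ which fixes $0$. By Lemma
\ref{lem:rational}, the inclusion $\cN\subset\cB$ is therefore isomorphic to the one in
Definition \ref{def:qr}, and $\cB=\cN\vee\iota_0(\cA)$. In particular $\Tr$ is
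semifinite on $\cZ$.

Let $X_0$ be the span of the invariant subbimodules of finite right dimension, and let
$r\in\cZ$ be the projection onto its orthogonal complement. Take a projection
$p\in\cZ^\Gamma$ of finite trace and $a\in\iota_0(\cA)$. The operator $T=apa^*$ is
$\Gamma$-invariant and has finite trace. By uniqueness, $\overline T$ is
$\Gamma$-invariant too. Its spectral projections $1_{[\varepsilon,\infty)}(\overline T)$
lie in $\cZ^\Gamma$ and have finite trace, so $\overline Tr=0$. By \eqref{eq:average},
$\Tr(Tr_0)=0$ for every projection $r_0\le r$ in $\cZ$ of finite trace. These
projections have supremum $r$, and hence $rap=0$.

Thus $X_0$ is invariant under left multiplication by $\iota_0(\cA)$ as well as by
$\cN$. It contains $\Omega$, so $X_0=X$.
\end{proof}

For the next proof we recall one fact about entropy. If $0\le T\le1$ has trace $1$ in a
semifinite von Neumann algebra, put $\Ent(T)=-\Tr(T\log T)$. By Jensen's inequality,
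$\Ent(T)$ is at most the logarithm of the trace of the support of $T$. The relative
entropy $D(T\|T')=\Tr(T\log T)-\Tr(T\log T')$ depends only on the two normal states
with densities $T$ and $T'$. It does not increase when both states are restricted to a
unital von Neumann subalgebra \cite[Chapter 5]{OP93}.

\begin{Proposition}\label{prop:growth}
If $\dim\cM_n\le C^{n+1}$ for all $n\ge0$, then \eqref{eq:D} holds.
\end{Proposition}

\begin{proof}
For finite $F\subset O$ put
\[
T_F=\int vev^*\,dv\ \in\langle\cB,e\rangle,
\]
where $dv$ is the Haar measure on the unitary group of the finite-dimensional algebra
$\cR^\circ_{F\cup\{0\}}$. We first show that
\begin{equation}\label{eq:entropy}
\Ent(T_F)\le\log C .
\end{equation}

Fix distinct points $t_1,\ldots,t_n\in[0,1]$. Put $\cP=\cB_{\{t_1,\ldots,t_n\}}$ and
$\cD_k=\cR^\circ_{F\cup\{t_k\}}$. Let $\Phi_k$ be the average of the conjugations by
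unitaries of $\cD_k$, acting on operators on $L^2(\cP)$. In
$\langle\cP,e_\cN\rangle$ define densities $W_0=e_\cN$ and $W_k=\Phi_k(W_{k-1})$. They
are all supported in the span of $\cR^\circ_{F\cup\{t_1,\ldots,t_n\}}\cN$, whose right
dimension is at most $C^{|F|+n}$. Thus
\[
0=\Ent(W_0)\le\Ent(W_k)\le(|F|+n)\log C .
\]
Since $W_k$ commutes with $\cD_k$, we have $\Tr(W_{k-1}\log W_k)=\Tr(W_k\log W_k)$, and
so
\[
\Ent(W_k)-\Ent(W_{k-1})=D(W_{k-1}\|W_k).
\]

The state with density $W_k$ is the average of the vector states of
$v_k\cdots v_1\Omega$, for independent Haar unitaries $v_i\in\cD_i$. Put
$\cQ=\cB_{\{t_1,\ldots,t_{k-1}\}}$. The subalgebra
$\langle\cP,e_\cQ\rangle\subset\langle\cP,e_\cN\rangle$ commutes with right
multiplication by the unitary $v_{k-1}\cdots v_1\in\cQ$. On this subalgebra, with its
own canonical trace, the states given by $W_{k-1}$ and $W_k$ therefore have the
densities $e_\cQ$ and $\Phi_k(e_\cQ)$. By monotonicity,
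\[
D(W_{k-1}\|W_k)\ge D\big(e_\cQ\,\|\,\Phi_k(e_\cQ)\big)=\Ent\big(\Phi_k(e_\cQ)\big).
\]
For $i\ge1$ we have
\[
\Tr\big(\Phi_k(e_\cQ)^i\big)=\int\tau\big(E_\cQ(x_1^*x_2)E_\cQ(x_2^*x_3)\cdots
E_\cQ(x_i^*x_1)\big)\,dx_1\cdots dx_i,
\]
where $x_1,\ldots,x_i$ range over the unitaries of $\cD_k$. Since $E_\cQ=E_\cN$ on
$\cD_k$, this equals $\Tr(T_F^i)$. These moments determine the entropy, so
$\Ent(\Phi_k(e_\cQ))=\Ent(T_F)$. Summing over $k$ gives
$n\Ent(T_F)\le(|F|+n)\log C$. Letting $n\to\infty$ proves \eqref{eq:entropy}.

In $L^2(\langle\cB,e\rangle,\Tr)$, the operator $T_F$ is the orthogonal projection of
$e$ onto the space of vectors which commute with $\cR^\circ_{F\cup\{0\}}$. These spaces
decrease as $F$ grows. Hence the net $(T_F)$ converges in $L^2$ to an operator
$0\le T\le1$. It commutes with $\cB$ by Lemma \ref{lem:rational}(iii). It is
$\Gamma$-invariant because $\gamma(T_F)=T_{\gamma(F)}$. The projections
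$1_{[\varepsilon,1]}(T)$ thus lie in $\cZ^\Gamma$ and have finite trace. It remains to
show that the projection $r$ onto the kernel of $T$ is zero.

Since $r$ commutes with $\cB$, we have $\|r\Omega\|^2=\Tr(er)=\Tr(T_Fr)$. Let
$0<\varepsilon<1$ and $q=1_{[\varepsilon,1]}(T_F)$, so that $\Tr(q)\le1/\varepsilon$.
Using $Tr=0$ and \eqref{eq:entropy}, we obtain
\[
\|r\Omega\|^2\le\Tr\big((1-q)T_F\big)+\big|\Tr\big(q(T_F-T)r\big)\big|
\le\frac{\log C}{\log(1/\varepsilon)}+\varepsilon^{-1/2}\|T_F-T\|_{2,\Tr}.
\]
Let $F$ increase to $O$, and then let $\varepsilon\to0$. This gives $r\Omega=0$, and
hence $r=0$.
\end{proof}

Theorem \ref{thm:growth} follows from Proposition \ref{prop:growth} and Theorem
\ref{thm:canonical}. The implication (a) $\Rightarrow$ (b) of Theorem \ref{thm:main}
follows from Proposition \ref{prop:qr} and Theorem \ref{thm:canonical}. In both cases a
sequence is realized by $\kappa=\iota_0\colon\cA\to\cB$.

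\subsection{Exchangeability and trivial tail algebras}\label{ss:exch}

\begin{Proposition}\label{prop:exch}
Let $\cM$ be generated by a quasi-regular spreadable sequence $\iota$, and let $c$ be
the canonical braiding. Then $\iota$ is exchangeable if and only if $c_{X,X}^2=1$.
\end{Proposition}

\begin{proof}
Suppose that $\iota$ is exchangeable, and let $s<t$ in $[0,1]$. There is an
automorphism $\sigma$ of $(\cR,\tau)$ which interchanges $\iota_s$ and $\iota_t$ and
fixes the other variables. Checking on generators, we find $\sigma j_s=j_t$ and
$\sigma j_t=j_s$. Hence $c_{X,X}=U_{(s,t)}^*\sigma U_{(s,t)}$, and this is an
involution.

Conversely, suppose that $c_{X,X}=c_{X,X}^*$. Interchanging two adjacent entries of a
tuple $\bt$ then multiplies $U_\bt$ by $1\ot c_{X,X}\ot1$, whichever of the two entries
is larger. So the relation $U_{\bt'}=U_\bt w_k$ in the proof of Theorem
\ref{thm:canonical} holds for tuples in any order, and so does \eqref{eq:model}. Hence
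the distribution of $(\iota_{t_0},\ldots,\iota_{t_{n-1}})$ does not depend on the order
of the points.
\end{proof}

The algebra $\cN$ is large even when the tail algebra is trivial. In that case,
however, the variables lie in finite-dimensional multiplets, and their moments are
values of diagrams in $\cC$.

\begin{Proposition}
Assume \eqref{eq:D} and $\cM^{\beta_0}=\Cset$. Then the tensor unit of $\cC$ is simple.
For $K\in\cK$, the space $K^\Gamma$ of invariant vectors is contained in $\cB$, and its
linear dimension is at most the right dimension of $K$. These spaces span
$H_{\{0\}}\supset\cM_0$. For $a_i\in K_i^\Gamma$ and indices $0\le k_i<n$,
\[
\tau\big(\lambda_{k_1}(a_1)\cdots\lambda_{k_p}(a_p)\big)\,\Omega
=\phi(a_1\ot\cdots\ot a_p),
\]
where $\phi\colon K_1\ot\cdots\ot K_p\to L^2(\cN)$ is the morphism
\[
\phi=(u^{\ot n})^*\,\ell_{k_1}(1\ot\ell_{k_2})\cdots(1\ot\ell_{k_p})(1\ot u^{\ot n}).
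\]
\end{Proposition}

\begin{proof}
The claim in the proof of Lemma \ref{lem:extension}, with $F=\emptyset$, gives
$X^\Gamma=H_{\{0\}}$ and $\cN^\Gamma=\cR_\emptyset=\Cset$. So the unit is simple. The
projection onto $X^\Gamma$ maps $K$ onto $K^\Gamma$, so these spaces span $X^\Gamma$.

For invariant vectors $a,a'$, the element $E_\cN(a^*a')\in L^1(\cN)$ is invariant, and
hence scalar. An orthonormal family in $K^\Gamma$ is therefore part of a basis of $K$,
which gives the dimension bound. It also follows that $\|a\ot\xi\|=\|a\|\,\|\xi\|$ for
$\xi\in X$. Thus $\xi\mapsto m_K(a\ot\xi)$ is bounded, and $a\in\cB$. Finally, the vector
$\phi(a_1\ot\cdots\ot a_p)$ is invariant, so it is a multiple of $\Omega$. Lemma
\ref{lem:lambda}(i) identifies the multiple.
\end{proof}

\section{\texorpdfstring{Constructions of representations of the monoids $S^+$ and $F^+$}{Constructions of representations of the two monoids}}
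\label{sec:constr}

We now start from an arbitrary braided inclusion $\cN\subset\cB$ and use the notation
of Subsection \ref{ss:braided}.

\subsection{Spreadable sequences from braided inclusions}

\begin{Proposition}\label{prop:power}
The vector $\Omega_n$ is a cyclic and separating trace vector for $\cB^{(n)}$. The
sequence $(\lambda_n)_{n\ge0}$ in $\cB^{(\infty)}$ is spreadable and quasi-regular.
\end{Proposition}

\begin{proof}
We first construct right multiplications. For $0\le k<n$ put $Z=X^{n-k-1}$. Let
$\lambda'_k(b)$ be right multiplication by $b$ on the last factor of $X^n$, conjugated
by the unitary $1_{X^k}\ot c_{Z,X}$. This is a normal representation of the opposite
algebra of $\cB$. Let $L\in\cK$ and $b\in L\cap\cB$. As in Lemma \ref{lem:lambda}(i), we
have $\lambda'_k(b)\xi=r_k(\xi\ot b)$, where
\[
r_k=(1_{X^k}\ot m'_L\ot1_Z)(1_{X^{k+1}}\ot c_{Z,L})\colon X^n\ot L\to X^n .
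\]

We claim that $\lambda_k(\cB)$ commutes with $\lambda'_i(\cB)$ for all $k$ and $i$. Since
the sets $K\cap\cB$ form a self-adjoint generating family, it suffices to prove
\begin{equation}\label{eq:assoc}
\ell_k(1_K\ot r_i)=r_i(\ell_k\ot1_L)\qquad\text{on }K\ot X^n\ot L .
\end{equation}
If $k<i$, the two maps act on different factors. If $k=i$, the two braidings act on
different factors, and \eqref{eq:assoc} is the associativity of multiplication in $\cB$.

If $k>i$, write $X^n=Y\ot W$ with $Y=X^k$. Then
\[
\ell_k=(1_Y\ot\mu)(c_{K,Y}\ot1_W),\qquad r_i=(\nu\ot1_W)(1_Y\ot c_{W,L})
\]
for morphisms $\mu\colon K\ot W\to W$ and $\nu\colon Y\ot L\to Y$. By naturality,
\begin{align*}
\ell_k(1_K\ot r_i)&=(\nu\ot\mu)(c_{K,Y\ot L}\ot1_W)(1_{K\ot Y}\ot c_{W,L}),\\
r_i(\ell_k\ot1_L)&=(\nu\ot\mu)(1_Y\ot c_{K\ot W,L})(c_{K,Y}\ot1_{W\ot L}).
\end{align*}
By \eqref{eq:hexagon}, both expressions equal
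$(\nu\ot\mu)(1_Y\ot c_{K,L}\ot1_W)(c_{K,Y}\ot c_{W,L})$. This proves the claim.

Both $\lambda_k(b)\Omega_n$ and $\lambda'_k(b)\Omega_n$ equal
$\Omega_k\ot b\ot\Omega_{n-k-1}$. For $x\in\cB^{(n)}$ we therefore have
\[
\langle x\lambda_k(b)\Omega_n,\Omega_n\rangle
=\langle x\Omega_n,\lambda'_k(b^*)\Omega_n\rangle
=\langle\lambda_k(b)x\Omega_n,\Omega_n\rangle .
\]
So $\Omega_n$ is a trace vector. It is cyclic by Lemma \ref{lem:lambda}(iii), and hence
separating. As noted after that lemma, the isometries $1\ot u\ot1$ now show that
$(\lambda_n)$ is spreadable.

Pass to the rational extension $(\lambda_t)_{t\in\Qset}$, and put
$\cQ=\bigvee_{t\ne0}\lambda_t(\cB)$. In $X^n$, the algebra generated by the
$\lambda_i(\cB)$ with $i\ne k$ has the $L^2$-space $X^k\ot L^2(\cN)\ot X^{n-k-1}$. Hence
$E_\cQ(\lambda_0(b))=\lambda_0(E_\cN(b))$. For $K\in\cK$, the span $\tilde K$ of
$\lambda_0(K\cap\cB)\cQ$ thus has the same finite right dimension over $\cQ$ as $K$ has
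over $\cN$.

By naturality, $c_{X,X}$ maps $X\ot K$ onto $K\ot X$, and $K\ot X$ onto $X\ot K$. By
Lemma \ref{lem:lambda}(iii), the sets $\lambda_t(\cB)\lambda_0(K\cap\cB)$ and
$\lambda_0(K\cap\cB)\lambda_t(\cB)$ therefore have the same span, both for $t>0$ and for
$t<0$. So $\tilde K$ is a $\cQ$-bimodule. Together these bimodules span the same space as
$\lambda_0(\cB)\cQ$. This space is invariant under $\cQ$ and $\lambda_0(\cB)$ and contains
the trace vector, so it is the whole $L^2$-space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (a) $\Rightarrow$ (b) was proved in Subsection \ref{ss:finite}, and the
last assertion is Proposition \ref{prop:exch}.

For (b) $\Rightarrow$ (a), let $\iota_n=\lambda_n\circ\kappa$. This sequence is spreadable
by Proposition \ref{prop:power}. Its rational extension is a $G$-invariant subalgebra of
the rational extension of $(\lambda_n)$. The projection $E_{\Qset\setminus\{0\}}$ is
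defined in terms of the action of $G$ alone. So the projection for $(\lambda_n)$
restricts to the projection for $\iota$. By Lemma \ref{lem:rational}(iii), the inclusions
which Definition \ref{def:qr} attaches to the two sequences form a commuting square. The
larger one is quasi-regular by Proposition \ref{prop:power}. Lemma \ref{lem:descent} shows
that the smaller one is quasi-regular too.
\end{proof}

\subsection{\texorpdfstring{Local representations of the Thompson monoid $F^+$}{Local representations of the Thompson monoid}}

Recall that a comultiplication is an embedding $\Delta\colon\cB\to\cB^{(2)}$ which agrees
with $\lambda_0$ on $\cN$, such that the isometry $R\colon b\mapsto\Delta(b)\Omega_2$ is a
morphism of $\cC$. Coassociativity is not assumed.

\begin{proof}[Proof of Theorem \ref{thm:thompson}]
Let $\Delta$ be a comultiplication. For $k<n$ put
$V_k=1_{X^k}\ot R\ot1\colon X^n\to X^{n+1}$. This isometry maps $\Omega_n$ to
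$\Omega_{n+1}$. By Lemma \ref{lem:lambda}(ii), it intertwines $\lambda_i$ with $\lambda_i$
for $i<k$, and $\lambda_i$ with $\lambda_{i+1}$ for $i>k$.

To treat $i=k$, put $w=c_{X^2,X^k}\ot1$. Naturality gives $V_kw_k=w(R\ot1)$, and so
\[
V_k\lambda_k(b)=w\big(\Delta(b)\ot1\big)w^*V_k .
\]
Now apply naturality and \eqref{eq:hexagon} to the morphisms
$\ell_0,\ell_1\colon K\ot X^2\to X^2$. By Lemma \ref{lem:lambda}(i), this gives
$w\lambda_i(b)w^*=\lambda_{k+i}(b)$ for $i=0,1$. Hence $w(\Delta(b)\ot1)w^*$ is the copy of
$\Delta(b)$ in positions $k$ and $k+1$.

It follows that $V_k$ implements an embedding $\cB^{(n)}\to\cB^{(n+1)}$. These embeddings
are compatible as $n$ grows, so they define an endomorphism $\alpha_k^\Delta$ of
$\cB^{(\infty)}$. The relations of $F^+$ and the first two relations in \eqref{eq:local}
hold because operators on different tensor factors commute. The third holds because
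$Ru=u\ot u$.

For the converse, condition \eqref{eq:D} holds by Subsection \ref{ss:finite}. We use the
canonical braided inclusion, which does not depend on the tower, and we now take the
largest tower $\cM_n=\cM^{\beta_{n+1}}$. Let $\rho$ be local. The second relation in
\eqref{eq:local} shows that $\alpha_k(\cM_n)\subset\cM_{n+1}$ for $k\le n$.

Fix an interval $[a,b]\subset[0,1]$, points $s$ and $t<t'$ in it, and put
$\hat O=\Qset\setminus[a,b]$. Let $F\subset\hat O$ be finite, with exactly $k$ points to the
left of $a$. We read $\alpha_k\colon\cM_{|F|}\to\cM_{|F|+1}$ as an embedding
\[
\Delta_F\colon\cR^\circ_{F\cup\{s\}}\to\cR^\circ_{F\cup\{t,t'\}} .
\]
The first relation in \eqref{eq:local} says that these maps are compatible with adding a
point to $F$ on the left of $a$. The second says the same for a point on the right of $b$.
The third says that $\Delta_F$ is the identity on $\cR^\circ_F$. By Lemma
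\ref{lem:rational}(iii), the maps $\Delta_F$ extend to an embedding
\[
\hat\Delta\colon\cR_{\hat O\cup\{s\}}\to\cR_{\hat O\cup\{t,t'\}}
\]
which is the identity on $\cR_{\hat O}$.

Taking only sets $F\subset O$, we see that $\hat\Delta$ restricts to an embedding
\[
\Delta\colon\cB\cong\cB_{\{s\}}\to\cB_{\{t,t'\}}\cong\cB^{(2)} .
\]
Its definition involves only the relative order of points. So $\Delta$ commutes with
$\Gamma$ and does not depend on $a,b,s,t,t'$. Thus it is a comultiplication.

Finally, let $k\le n$, and choose $t_0<\cdots<t_n$ in $[0,1]$ and $[a,b]$ such that $s=t_k$
is the only one of these points in $[a,b]$. Then $\hat\Delta$ fixes $j_{t_i}(\cB)$ for
$i\ne k$ and acts as $\Delta$ on $j_{t_k}(\cB)$. So it acts as $\alpha_k^\Delta$ on
$\cB_{\{t_0,\ldots,t_n\}}\cong\cB^{(n+1)}$. On the subalgebra
$\cR^\circ_{\{t_0,\ldots,t_n\}}\cong\cM_n$ it acts as $\alpha_k$, by definition. Hence the
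embedding \eqref{eq:embedding} intertwines $\alpha_k$ with $\alpha_k^\Delta$.
\end{proof}

For every representation of $F^+$, the endomorphism $\rho(g_0)$ defines a stationary Markov
process whose generating algebra is the common fixed point algebra of the $\rho(g_k)$,
$k\ge1$ \cite[Subsection 4.3]{KKW}. Each comultiplication of a braided inclusion therefore
gives a stationary Markov process on $\cB^{(\infty)}$. When $\cN=\Cset$ and $c$ is the flip,
these are tensor product examples as in \cite[Subsection 5.1]{KKW}.

\end{document}
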